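# Existence of nonspherical vacuum black holes in all dimensions $d\geq 6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vacuum Einstein equations have asymptotically flat black hole solutions with nonspherical horizons in every dimension $d\ge6$. In the static case we construct solutions with any number of thin $S^2\times S^{d-4}$ horizons, with or without a central black hole, and compute their conical excesses. With rotation we obtain balanced solutions, regular on and outside the horizons. These include black rings for all $d$, black holes with $S^2\times S^{d-4}$ horizon for all odd $d$, and the corresponding Saturns and multi-rings. The method also gives five-dimensional multi-rings with only one rotational Killing field.

**Keywords:** black holes, higher dimensions, existence theorems

## 1 Introduction

The black ring of Emparan and Reall [1] showed that a vacuum black hole in five dimensions need not have a spherical horizon. Black Saturns, dirings and bicycling rings are now also known in closed form [2]. These constructions use $d-3$ commuting rotational symmetries, and for $d\ge6$ an asymptotically flat spacetime cannot have that many. The existence theorems based on harmonic maps therefore require Kaluza–Klein asymptotics there [3].

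For $d\geq6$, Kleihaus, Kunz, Radu and Rodriguez [4], building on [5], gave numerical evidence for static black holes with $S^2\times S^{d-4}$ horizon, and for generalized Saturns and dirings. Their solutions have $d\le7$, at most two horizons, and conical singularities. They left open whether rotation can remove these singularities. Balanced black rings in $d=6,7$ [6] and balanced $S^2\times S^3$ black holes in $d=7$ [7] were later found, again numerically.

For arbitrary $d$, the evidence comes from matched asymptotic expansions and the blackfold approach [8, 9, 10]. This work predicts thin black holes whose horizon is a product of large odd spheres and one small sphere, and it gives their angular velocities. It does not control the remainder of the expansion. We know of no earlier existence proof for an asymptotically flat vacuum black hole with nonspherical horizon in $d\geq6$.

The purpose of this paper is to give such a proof. For sufficiently thin horizons we obtain the following solutions of the full nonlinear equations.

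- The static configurations of [4] exist for every $d$ and any number of horizons, and all their conical singularities are excesses (Theorem 1).
- Balanced solutions exist for all the products of round odd spheres predicted in [9], and for finite concentric collections of them (Theorem 2).
- There are regular $d=5$ multi-rings with exactly two independent Killing fields (Theorem 3).

The proof is a gluing construction. Its outline is standard in geometric analysis [11], and small black holes have been glued into four-dimensional backgrounds in [12, 13]. The gauge, and the treatment of a stationary horizon as the origin of polar coordinates, follow [14]. The leading-order balance condition is that of [8, 9, 15]. What we add is that this condition is sufficient, for the families above, for an exact solution to exist.

Section 2 reduces the Einstein equations to finitely many balance conditions. These are solved for static black holes in Section 3 and for rotating ones in Section 4. Appendix A determines the zero modes of the black brane, and Appendix B evaluates the force on it.

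## 2 The general formalism

### 2.1 The field equations and the input data

Let $\eta$ be the Minkowski metric on $\mathbb R_t\times\mathbb R^{d-1}$, with $d\ge5$, and let $G\subset O(d-1)$ be a compact group. *Invariant* means invariant under $\mathbb R_t\times G$. We prescribe:

- finitely many distinct $G$-orbits $\mathcal O_j\subset\mathbb R^{d-1}$, of dimensions $p_j$, with $m_j=d-2-p_j\ge2$ (an orbit may be disconnected, or be the origin);
- thicknesses $r_j=\varepsilon\mu_j$, with $\mu_j>0$ fixed and $\varepsilon$ small;
- infinitesimal generators $\zeta_j$ of $G$ which commute with $G$ and satisfy $|\zeta_j|<1$ on $\mathcal O_j$.

Near a single orbit we drop the index $j$ and call the thickness $r_0$. The Killing field
$$V=\gamma(\partial_t+\zeta),\qquad \gamma=(1-|\zeta|^2_{\mathcal O})^{-1/2},$$
is a unit vector on the worldvolume $\mathbb R\times\mathcal O$.

Fix $o\in\mathcal O$. Let $H$ be its stabilizer, $N\cong\mathbb R^{m+1}$ the normal space at $o$, and $N^H$ the subspace fixed by $H$. Let $K(X,Y)=(\nabla_XY)^\perp$ be the second fundamental form of the worldvolume. We define the force
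$$F=\operatorname{tr}K-(m-1)K(V,V)\in N^H. \tag{2.1}$$
The condition $F=0$ is Carter's equation for a black brane [9, 15].

Given a background $\bar g$, we put $g=\bar g+h$ and use the Einstein–DeTurck operator
$$\mathcal E(h)=\operatorname{Ric}(g)-\tfrac12\mathcal L_\xi g,\qquad \xi^\mu=g^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}(g)-\Gamma^\mu_{\alpha\beta}(\bar g)\big). \tag{2.2}$$
We write $\mathcal E(h)=E+Lh+Q(h)$. Here $E=\operatorname{Ric}(\bar g)$, $2L=\Delta_L$ is the Lichnerowicz operator of $\bar g$, and $Q$ is at least quadratic.

A time-reversing isometry which preserves each orbit and sends $V_j$ to $-V_j$ may be added to the symmetry group without changing the arguments.

### 2.2 Known solutions

#### 2.2.1 Minkowski space near an orbit

Choose an $H$-invariant complement of $\operatorname{Lie}H$ in the symmetry algebra which contains $V$. Give it a basis $V,Z_1,\dots,Z_p$ that is orthonormal at $o$. The map
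$$(T,v,y)\mapsto e^{TV}e^{v^iZ_i}(o+y),\qquad y\in N,$$
defines local coordinates, and $r=|y|$ is the distance to $\mathcal O$.

Transport the coframe $(dT,dv,dy)$ away from $T=v=0$ by the same group elements. In the resulting coframe an invariant tensor has components that depend on $y$ only. Conversely, any $H$-equivariant set of such components defines an invariant tensor. We thus identify invariant tensors near $\mathcal O$ with $H$-invariant, $(T,v)$-independent tensors on $\mathbb R^{1,p}\times N$. In particular,
$$\eta=\eta_0+O(|y|),\qquad \eta_0=-dT^2+dv^2+dy^2 .$$

In *rescaled variables* we divide $T,v,y$ by $r_0$ and the metric by $r_0^2$, and we write $\rho=r/r_0$. The transported coframe differs from the coordinate coframe by terms $W\otimes dv^i$, where $W$ is $\partial_T$, $\partial_v$ or a rotation of $N$. The coefficients come from the Maurer–Cartan form. They are smooth functions of $r_0v$ which vanish at $v=0$, and those of the rotations carry one more factor $r_0$.

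Evaluating a covariant second-order operator at $v=0$ therefore gives an operator in $y$ alone, which obeys the following rule.

> **Counting rule.** The operator depends smoothly on $r_0$. At $r_0=0$ it is the operator for $(T,v)$-independent tensors on $\mathbb R^{1,p}\times N$. Each power of $r_0$ either replaces a $y$-derivative or comes with a factor of $y$. It therefore costs a factor $r_0\rho=r$ relative to the natural size $\rho^{-2}$ of the operator.

#### 2.2.2 The black brane

In isotropic coordinates the black $p$-brane is
$$g_B=-A^2dT^2+dv^2+B^2dy^2,\qquad A=\frac{1-U}{1+U},\quad B=(1+U)^{\frac2{m-1}},\quad U=\tfrac14\rho^{1-m}. \tag{2.3}$$
Its horizon is at $U=1$, where $\rho=\rho_H<1$. In rescaled variables its surface gravity is $\kappa_0=(m-1)/2$.

The substitution $dT=-i\,d\tau$, with $\tau$ of period $2\pi/\kappa_0$, turns $g_B$ into $\mathcal S\times\mathbb R^p$. Here $\mathcal S\cong\mathbb R^2\times S^m$ is the complete Euclidean Schwarzschild–Tangherlini space.

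On $T$-independent tensors this substitution is algebraic, so it commutes with covariant operators and requires no analyticity. It turns a real tensor into a complex tensor fixed by conjugation combined with $\tau\to-\tau$. We always measure regularity at the horizon on $\mathcal S$. The fields $W$ above are smooth on $\mathcal S\times\mathbb R^p$, so the counting rule holds up to and including the horizon.

All Hölder norms below are scale invariant: near a point at radius $\rho$, lengths are measured in units of $\rho$. Consider $(\tau,v)$-independent tensors on $\mathcal S\times\mathbb R^p$. Let $\mathcal X_\sigma$ consist of those that are $O(\rho^{-\sigma})$ in $C^{2,1/2}$, and $\mathcal Y_\sigma$ of those that are $O(\rho^{-\sigma-2})$ in $C^{0,1/2}$. Let $\langle\cdot,\cdot\rangle$ be the $L^2$ pairing on $\mathcal S$, per unit $\tau$.

**Lemma.** *Let $m\ge2$ and $0<\sigma<m-1$.*

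*(i) The map $\nabla^*\nabla:\mathcal X_\sigma\to\mathcal Y_\sigma$ is an isomorphism on tensors of any rank.*

*(ii) For $e\in N$ there is a harmonic function $x_e=e\cdot y+O(\rho^{2-m})$ on $\mathcal S$. Its Hessian $k_e$ is $O(\rho^{-m})$, and for $e\neq0$ it does not vanish identically near the horizon.*

*(iii) On symmetric 2-tensors, the kernel of $\Delta_L:\mathcal X_\sigma\to\mathcal Y_\sigma$ is spanned by the $k_e$. The range is their orthogonal complement.*

The proof is in Appendix A. The modes $k_e$ are the translations of the brane. We set $\hat k_e=\chi_0(\rho)k_e$, where $\chi_0\ge0$ has compact support and is a positive constant near the horizon. We normalize $\chi_0$ so that
$$\langle\hat k_e,k_{e'}\rangle=\tfrac12|S^m|\,e\cdot e'. \tag{2.4}$$

### 2.3 A metric ansatz

#### 2.3.1 The background

Fix a small $r_*$ such that the tubes $r\le3r_*$ are embedded and disjoint. Outside the tubes put $\bar g=\eta$. Inside a tube, for $\rho>\rho_H$, put
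$$\bar g=\eta_0+\beta(\rho)(\eta-\eta_0)+\chi(r)\,b,\qquad b=g_B-\eta_0 . \tag{2.5}$$
Here $\beta=0$ for $\rho\le1$ and $\beta=1$ for $\rho\ge2$, while $\chi=1$ for $r\le r_*$ and $\chi=0$ for $r\ge2r_*$. Near the horizon, $\bar g$ has exactly the components (2.3).

#### 2.3.2 Conical singularities

In Section 3 only, we allow struts. There $G=O(d-3)\times O(2)$ acts on $(z,w)\in\mathbb R^{d-3}\times\mathbb R^2$, and $\psi$ is the polar angle of $w$. The orbits are spheres $\{|z|=R_j,\ w=0\}$, which have $m=2$, and possibly the origin.

For each sphere choose a smooth invariant function $f_j$ on its complement, with bounded support, such that:

- $f_j=1$ near the part $|z|<R_j$ of the axis $w=0$, and $f_j=0$ near the part $|z|>R_j$;
- in the $j$-th tube, $f_j$ depends only on the angle $\theta$ between $y$ and the outward unit vector $e_R=z/|z|$;
- $f_j$ is constant in each of the other tubes.

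For real parameters $\alpha_j$ put $f=\sum\alpha_jf_j$. Let $\Phi$ act on invariant tensors by $d\psi\to e^{\varepsilon f}d\psi$. The physical metric is now $\Phi(\bar g+h)$, the reference metric in (2.2) is $\Phi\bar g$, and we conjugate all operators by $\Phi$.

Where $f$ is locally constant, $\Phi$ is a local change of coordinates and the operators are unchanged. Thus the equation for $h$ has no singularity on the axis, although the physical metric has cone angle $2\pi e^{\varepsilon f}$ there.

On the support of $df$ we have $|w|\ge cr$, so the operators change by a relative amount $O(\varepsilon)$. This respects the counting rule. With struts, the force on a sphere is defined as
$$F_j=\operatorname{tr}K+\frac{\alpha_j}{\mu_j}\,e_R . \tag{2.6}$$

#### 2.3.3 Norms and estimates

Extend $r$ to a positive invariant function equal to $|x|$ far away. Let $\omega$ be a positive weight equal to $r^{-1/4}$ in the tubes and to $|x|^{-(d-3)+1/4}$ far away.

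Let $\mathcal X$ be the space of real invariant tensors that are $O(\omega)$ in scale-invariant $C^{2,1/2}$. Let $\mathcal Y$ be the space of those that are $O(\omega r^{-2})$ in $C^{0,1/2}$. We measure tensors on $\mathcal S$ inside the tubes, and by Cartesian components outside. The two measures are uniformly equivalent where $\rho\ge1$.

The *parameters* $\zeta_j,\alpha_j$ will range over a compact box. All constants below are independent of them and of $\varepsilon$. We need three estimates.

**(a)** $\|E\|_{\mathcal Y}\le C\varepsilon$.

For $\rho\le2$, the counting rule and $\operatorname{Ric}(g_B)=0$ give $r^2|E|\le C\varepsilon$. For $\rho\ge2$ and $r\le r_*$ we have $\bar g=\eta+b$. Its Ricci tensor vanishes if $b$ is set to zero, and also if $r_0$ is set to zero in rescaled variables. Hence $r^2|E|\le Cr|b|\le C\varepsilon$. The cutoff $\chi$ and the struts contribute $O(\varepsilon)$ to $r^2|E|$, and $E$ has bounded support.

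**(b)** For $h,h'$ of norm $O(\varepsilon)$,
$$\|Q(h)-Q(h')\|_{\mathcal Y}\le C\varepsilon^{-1/4}(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X})\|h-h'\|_{\mathcal X}.$$
Indeed, $\omega\le C\varepsilon^{-1/4}$, and $\bar g$ and its inverse are bounded with all scale-invariant derivatives.

**(c)** On tensors supported in $r\le\varepsilon^{1/4}$, $L$ differs from the brane operator $L_B=\frac12\Delta_L(g_B)$ by $O(\varepsilon^{1/4})$ in norm. On tensors supported in $r\ge\varepsilon^{3/4}$, it differs by $O(\varepsilon^{1/4})$ from $-\frac12\Delta_{\mathbb R^{d-1}}$ acting on Cartesian components.

The first statement is the counting rule. The second follows from $|b|\le C\varepsilon/r$.

### 2.4 The existence procedure

**Proposition.** *For small $\varepsilon$ and all values of the parameters, there are $h\in\mathcal X$ with $\|h\|_{\mathcal X}\le C\varepsilon$ and vectors $\lambda_j\in N_j^{H_j}$ such that*
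$$\mathcal E(h)=\sum_j r_j\,\hat k_{\lambda_j},\qquad \lambda_j=F_j+O(\varepsilon^{3/8}). \tag{2.7}$$
*Each $\hat k$ is written in the rescaled variables of its tube. The $\lambda_j$ depend continuously on the parameters.*

*If all $\lambda_j$ vanish, then $g$ is an asymptotically flat vacuum metric. Apart from the prescribed struts, it is smooth on and outside nondegenerate event horizons generated by the $V_j$.*

We prove this in four steps, and treat the horizons and infinity in Section 2.5.

**Step 1: the linear problem.** In each tube write $r=\varepsilon^n$, and choose fixed smooth cutoff functions of $n$:

| cutoff | equals 1 for | equals 0 for |
|---|---|---|
| $\pi_j$ | $n\ge3/5$ | $n\le2/5$ |
| $\tilde\pi_j$ | $n\ge2/5$ | $n\le1/4$ |
| $\tilde\pi_{\rm out}$ | $n\le3/5$, and outside the tubes | $n\ge3/4$ |

Put $\pi_{\rm out}=1-\sum\pi_j$. Each $\tilde\pi$ equals 1 on the support of the corresponding $\pi$. All scale-invariant derivatives of these cutoffs are $O(1/|\log\varepsilon|)$.

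Let $J\in\mathcal Y$. By the Lemma with $\sigma=1/4$, there is a unique pair $(h_j,e_j)$ with
$$L_Bh_j=\pi_jJ+\hat k_{e_j},\qquad \langle h_j,\hat k_e\rangle=0\ \text{ for all }e .$$
Uniqueness preserves reality and $H$-invariance, so $e_j\in N_j^{H_j}$. The weight is a pure power of $r$. Hence $h_j$ and $\hat k_{e_j}$ are bounded in the weighted norms by $C\|J\|_{\mathcal Y}$, uniformly in $\varepsilon$.

Next solve $-\frac12\Delta h_{\rm out}=\pi_{\rm out}J$ on $\mathbb R^{d-1}$ by the Newton potential. The potential of $\omega r^{-2}$ is $O(\omega)$. Near an orbit this holds because the codimension is $m+1$ and $0<\frac14<m-1$. At infinity it holds because the decay rate of $\omega$ lies between $0$ and $d-3$. Schauder estimates control the derivatives.

Set $h=\tilde\pi_{\rm out}h_{\rm out}+\sum\tilde\pi_jh_j$. By (c) and the bound on the cutoffs,
$$\Big\|Lh-J-\sum\hat k_{e_j}\Big\|_{\mathcal Y}\le \frac{C}{|\log\varepsilon|}\|J\|_{\mathcal Y}.$$
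A Neumann series now gives a uniformly bounded map $\mathcal R:\mathcal Y\to\mathcal X$ such that $L\mathcal RJ-J$ is a sum of terms $\hat k_{e_j}$ with $e_j\in N_j^{H_j}$.

**Step 2: the nonlinear problem.** By (a) and (b), the map $J\mapsto-E-Q(\mathcal RJ)$ preserves a ball of radius $C\varepsilon$ in $\mathcal Y$, and has Lipschitz constant $O(\varepsilon^{3/4})$ there. For its fixed point, $h=\mathcal RJ$ solves the first equation in (2.7). This defines the $\lambda_j$.

To compare nearby parameter values, identify tensors that have the same components near the orbits, and interpolate to the identity by a cutoff. All the operators above then depend continuously on the parameters in norm. So do the fixed point and the $\lambda_j$.

**Step 3: the value of $\lambda$.** In rescaled variables, $h=O(\varepsilon^{3/4}\rho^{-1/4})$ with two derivatives. By the counting rule, $E=r_0E_1+O(\varepsilon^2)$ for $r\le r_*$, where $E_1$ does not depend on $\varepsilon$. Appendix B shows that
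$$E_1=O(\rho^{-m}),\qquad \langle E_1,k_e\rangle=\tfrac12|S^m|\,F\cdot e . \tag{2.8}$$

Let $\Lambda=\varepsilon^{-1/2}$, and let $\chi_\Lambda$ fall from 1 to 0 between $\rho=\Lambda$ and $\rho=2\Lambda$. Pair the first equation in (2.7) with $\chi_\Lambda k_e$. By (2.4), the right side gives $\frac12|S^m|r_0\,\lambda\cdot e$. On the left, $|k_e|\,d\mathrm{vol}\le C\,d\rho$ after angular integration, so
$$\begin{aligned}
\langle E,\chi_\Lambda k_e\rangle&=r_0\langle E_1,k_e\rangle+O(\varepsilon\Lambda^{1-m}+\varepsilon^2\Lambda),\\
\langle L_Bh,\chi_\Lambda k_e\rangle&=\langle h,[L_B,\chi_\Lambda]k_e\rangle=O(\varepsilon^{3/4}\Lambda^{-5/4}),\\
\langle (L-L_B)h,\chi_\Lambda k_e\rangle&=O\Big(\varepsilon^{7/4}\int\rho^{-5/4}d\rho\Big),\\
\langle Q(h),\chi_\Lambda k_e\rangle&=O\Big(\varepsilon^{3/2}\int\rho^{-5/2}d\rho\Big).
\end{aligned}$$
Every error is $O(\varepsilon^{11/8})$. Dividing by $r_0$ gives $\lambda=F+O(\varepsilon^{3/8})$.

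**Step 4: the gauge condition.** Suppose that all $\lambda_j=0$, so that $\mathcal E(h)=0$. In a tube this is a quasilinear system on $\mathcal S$, whose scalar principal symbol is close to that of the Laplacian. It is therefore elliptic, even in an ergoregion. Outside the tubes it is elliptic on $\mathbb R^{d-1}$. Hence $h$ is smooth, with weighted bounds on all derivatives.

The Bianchi identity gives
$$D\xi:=\nabla^\mu\nabla_\mu\xi+\operatorname{Ric}(\xi)=0,$$
and $\xi$ lies in the analogue of $\mathcal X$ for 1-forms. Since $h=O(\varepsilon^{3/4})$, the operator $D$ satisfies the analogue of (c). Its models are $-\nabla^*\nabla$ on $\mathcal S$ and the flat Laplacian.

Apply part (i) of the Lemma to each $\pi_j\xi$, and the Newton potential estimate to $\pi_{\rm out}\xi$. Since $D(\pi\xi)=[D,\pi]\xi$, summing gives
$$\|\xi\|_{\mathcal X}\le C|\log\varepsilon|^{-1}\|\xi\|_{\mathcal X}.$$
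Thus $\xi=0$ and $\operatorname{Ric}(g)=0$.

### 2.5 Regularity and physical quantities

**Infinity.** For large $|x|$ the equation reads $\Delta h=O(|x|^{-2d+9/2})$. This source decays faster than $|x|^{1-d}$, so $g-\eta=O(|x|^{3-d})$, with the corresponding decay of derivatives.

**The horizons.** Let $\varrho$ be the distance to the horizon in $\mathcal S$. A smooth $\tau$-independent symmetric tensor is a combination of $d\varrho^2+\kappa_0^2\varrho^2d\tau^2$ and of products of $\varrho\,d\varrho$, $\varrho^2d\tau$ and 1-forms on $S^m\times\mathbb R^p$. The coefficients are smooth in $\varrho^2$ and in the angles. With $X_\pm=\varrho e^{\pm\kappa_0T}$ we have
$$\varrho^2=X_+X_-,\qquad d\varrho^2-\kappa_0^2\varrho^2dT^2=dX_+dX_-,\qquad 2\kappa_0\varrho^2dT=X_-dX_+-X_+dX_- .$$
The field $\partial_T$ in the coframe is also smooth in these coordinates. So $g$ extends smoothly to a bifurcate Killing horizon of $V$. Its cross-section is the normal sphere bundle of $\mathcal O$, which is $\mathcal O\times S^m$ in all our examples.

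**Causality.** For $r\ge\varepsilon^{1/2}$ the metric is close to $\eta$, so $dt$ and $\partial_t$ are timelike. For $r\le\varepsilon^{1/2}$, the form $dt$ has components $\gamma\,dT+c\cdot dv$ with $\gamma^2-|c|^2=1$. There
$$A^2g^{-1}(dt,dt)=-\gamma^2+A^2|c|^2+o(1)<0,\qquad g(V,V)=-A^2(1+o(1)).$$
Thus $t$ is a time function on the exterior, and at each exterior point some generator of $\mathbb R_t\times G$ is timelike.

The set of exterior points that can send a timelike curve to infinity is open and invariant. It is also closed, since a timelike generator moves any limit point to another limit point in its own future. It is therefore the whole exterior. The same holds with time reversed, so the Killing horizons are event horizons. This completes the proof of the Proposition. ∎

The Hawking temperature and the horizon area are
$$T_H=\frac{m-1}{4\pi\gamma r_0},\qquad A_H=\gamma\,|\mathcal O|\,|S^m|\,r_0^m\big(1+O(\varepsilon^{3/4})\big). \tag{2.9}$$

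It remains to solve $\lambda_j=0$. We use the Poincaré–Miranda theorem: a continuous map from a box in $\mathbb R^n$ to $\mathbb R^n$ has a zero if each component has opposite signs on the corresponding pair of opposite faces.

## 3 General results for static black holes

As in [4], let $\delta$ be $2\pi$ minus the cone angle, so that $\delta<0$ is a conical excess.

**Theorem 1.** *Let $d\ge5$, $0<R_1<\dots<R_n$ and $\mu_1,\dots,\mu_n>0$. For all small $\varepsilon$ there is a static, asymptotically flat vacuum solution with symmetry $\mathbb R_t\times O(2)\times O(d-3)$ and $n$ nondegenerate horizons of topology $S^2\times S^{d-4}$. To leading order, the two spheres of the $j$-th horizon have radii $r_j=\varepsilon\mu_j$ and $R_j$. A central $S^{d-2}$ horizon of radius proportional to $\varepsilon$ may be included.*

*The solution is regular except for conical singularities on the finite segments of the $\psi$-axis. On the segment just inside the $j$-th horizon,*
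$$\delta_j=-2\pi(d-4)\sum_{i\ge j}\frac{r_i}{R_i}+O(\varepsilon^{11/8})<0 . \tag{3.1}$$

*Proof.* Use the data of Section 2.3.2 with $\zeta_j=0$, and impose the symmetry $t\to-t$. At the origin $N^H=0$, so the central black hole gives no condition. For a sphere, $N^H=\mathbb Re_R$, and (2.6) becomes
$$F_j=\Big(\frac{\alpha_j}{\mu_j}-\frac{d-4}{R_j}\Big)e_R .$$

Let the $\alpha_j$ range over a fixed box centred at $\alpha_j^*=(d-4)\mu_j/R_j$. By (2.7) and the Poincaré–Miranda theorem, all $\lambda_j$ vanish at some point of the box. At that point $\alpha_j=\alpha_j^*+O(\varepsilon^{3/8})$.

The cone angle just inside the $j$-th horizon is $2\pi\exp(\varepsilon\sum_{i\ge j}\alpha_i)$, which gives (3.1). On the unbounded segment $f=0$, so the axis is regular there. ∎

The symmetries force the metric into the form $-f_0dt^2+g_{(2)}+f_2d\psi^2+f_3d\Omega_{d-4}^2$. In isothermal coordinates for $g_{(2)}$ this is the ansatz of [4]. The generalized black ring is the case $n=1$, the generalized Saturn is $n=1$ with a central horizon, and the generalized diring is $n=2$.

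The exact static ring in $d=5$ provides a check. In the notation of Appendix A.1 of [4],
$$\delta=2\pi\Big(1-\sqrt{\tfrac{b+a}{b-a}}\Big),\qquad T_H=\frac1{4\pi a}\sqrt{\tfrac{a+b}2}.$$
For $a\ll b$ one has $R^2\simeq2b$ and $r_0=1/(4\pi T_H)\simeq2a/R$. Hence $\delta\simeq-2\pi a/b\simeq-2\pi r_0/R$, in agreement with (3.1).

## 4 Rotating black holes with a nonspherical horizon topology

### 4.1 Balanced rings, Saturns and products of spheres

Write
$$\mathbb R^{d-1}=\mathbb C^{k_1}\times\dots\times\mathbb C^{k_\ell}\times\mathbb R^q,\qquad G=U(k_1)\times\dots\times U(k_\ell)\times O(q),$$
with $q\ge0$ and coordinates $(z_1,\dots,z_\ell,w)$. Let $\partial_{\varphi_a}$ generate the phase rotation of $z_a$.

Choose finitely many distinct vectors $(R_{j1},\dots,R_{j\ell})\in[0,\infty)^\ell$, and put
$$\mathcal O_j=\{|z_a|=R_{ja},\ w=0\}\cong\prod_{a:\,R_{ja}>0}S^{2k_a-1}.$$
Assume that $m_j=d-2-\dim\mathcal O_j\ge2$.

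**Theorem 2.** *For any $\mu_j>0$ and all small $\varepsilon$, there is a stationary, $G$-invariant, asymptotically flat vacuum solution with nondegenerate horizons of topologies $\mathcal O_j\times S^{m_j}$ and thicknesses $\varepsilon\mu_j$. It is smooth on and outside the horizons, with no conical singularities, and its exterior has no closed causal curves.*

*The $j$-th horizon is generated by $\partial_t+\sum_a\Omega_{ja}\partial_{\varphi_a}$. Here $\Omega_{ja}=0$ if $R_{ja}=0$, and otherwise*
$$\Omega_{ja}R_{ja}=\pm\sqrt{\frac{2k_a-1}{d-3}}+O(\varepsilon^{3/8}), \tag{4.1}$$
*with any prescribed signs.*

*Proof.* Consider one orbit, and let $a$ run over the indices with $R_a>0$. The stabilizer contains $-1$ on $\mathbb R^q$ and on the remaining complex factors. So $N^H$ is spanned by the radial unit vectors $e_a$.

Take as parameters $u_a=\gamma\Omega_aR_a$. They are unrestricted real numbers, and $\gamma^2=1+\sum u_a^2$. Then
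$$\operatorname{tr}K=-\sum_a\frac{2k_a-1}{R_a}e_a,\qquad K(V,V)=-\sum_a\frac{u_a^2}{R_a}e_a,$$
and therefore
$$F=\sum_a\frac{(m-1)u_a^2-(2k_a-1)}{R_a}\,e_a . \tag{4.2}$$

Each component depends on its own parameter only, and changes sign at $u_a^*=\pm\sqrt{(2k_a-1)/(m-1)}$. Take a small fixed box around these values, for all orbits at once. By (2.7) and the Poincaré–Miranda theorem, all $\lambda_j$ vanish at a point with $u_a=u_a^*+O(\varepsilon^{3/8})$.

At $u^*$ we have $\gamma^2=1+p/(m-1)=(d-3)/(m-1)$, which gives (4.1). The Proposition gives the remaining statements. ∎

The leading term in (4.1) is the blackfold prediction [8, 9]. The main cases are:

| $\mathbb R^{d-1}$ | horizon | dimensions |
|---|---|---|
| $\mathbb C\times\mathbb R^{d-3}$ | $S^1\times S^{d-3}$ | all $d\ge5$ |
| $\mathbb C^k\times\mathbb R^2$ | $S^{d-4}\times S^2$ | all odd $d\ge5$ |
| $\mathbb C^k\times\mathbb R^q$, $q\ge2$ | $S^{2k-1}\times S^q$ | $d=2k+q+1$ |
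| $\mathbb C\times\dots\times\mathbb C\times\mathbb R^q$ | $T^\ell\times S^{d-2-\ell}$ | $d\ge\max(2\ell+1,\ell+4)$ |

In every row one may take any number of concentric components and add a central black hole. The second row gives balanced versions of all the configurations of [4] in every odd dimension. It includes the $d=7$ black hole with equal angular momenta sought in Section 4.2.2 of [4] and found numerically in [7].

### 4.2 Solutions with a single rotational symmetry

The rigidity theorem guarantees one rotational Killing field for a rotating black hole, and Reall conjectured that solutions with only one exist [16]. Helical black rings provide perturbative examples [9]. The Proposition gives exact examples with a disconnected horizon.

**Theorem 3.** *For every $n\ge3$ there is a regular, stationary, asymptotically flat vacuum solution in $d=5$ with $n$ horizons of topology $S^1\times S^2$, whose exterior has exactly two independent Killing fields.*

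*Proof.* Let $G\subset U(2)$ be generated by the scalars $e^{i\varphi}$, by $\operatorname{diag}(1,e^{2\pi i/n})$, and by the exchange $z_1\leftrightarrow z_2$. The orbit of $o=(R/\sqrt2)(1,1)$ consists of $n$ disjoint circles of radius $R$, lying in distinct complex lines.

The exchange fixes $o$ and acts as $-1$ on $\mathbb C(1,-1)$. Hence $N^H$ is the radial line. With $\zeta=\Omega\partial_\varphi$ and $u=\gamma\Omega R$, the radial force is $(u^2-1)/R$. It changes sign at $u=1$, so a balanced solution exists for all small $\varepsilon$.

Suppose that, along a sequence $\varepsilon\to0$, there were Killing fields $Z_\varepsilon$ outside the span of $\partial_t$ and $\partial_\varphi$. Normalize their 1-jets at a fixed point to be of unit length and orthogonal to the jets of these two fields. Away from the circles, $g\to\eta$ in $C^2$. The Killing transport equations then give a subsequence converging locally to a Poincaré generator $Z$ outside that span.

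At fixed $r\le r_*$ we have $|\partial^2h|\le C\varepsilon r^{-9/4}$. The Kretschmann scalar therefore satisfies
$$R_{\mu\nu\alpha\beta}R^{\mu\nu\alpha\beta}=12\,r_0^2\,r^{-6}\big(1+O(r^{3/4})+o(1)\big)\qquad(\varepsilon\to0). \tag{4.3}$$
It is constant along the flow of $Z_\varepsilon$.

If $Z$ were transverse to a worldsheet somewhere, one of its flow lines would join points at small distances $r'\ll r''$ while avoiding the worldsheets. The flow of $Z_\varepsilon$ would approximate this arc, contradicting (4.3). So $Z$ is tangent to all $n$ worldsheets.

Tangency at all times excludes boosts, and the common centre of the circles excludes spatial translations. The rotation part of $Z$ acts on each of the $n$ complex lines as an imaginary scalar. Two of these lines span $\mathbb C^2$, so the rotation part is complex linear. It has three distinct eigenlines, so it is a multiple of $\partial_\varphi$. This contradicts the choice of $Z$. ∎

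## 5 Conclusions

We have reduced the vacuum equations for thin black branes on group orbits to finitely many balance conditions, with a controlled remainder. Solving these conditions with struts gives the static generalized rings, Saturns and dirings in every dimension. Solving them with rotation gives regular nonspherical black holes in every $d\ge6$.

The results require $\varepsilon$ to be below a threshold which depends on the data and which we have not estimated. The fat solutions found numerically in [4, 6, 7] are therefore not covered, and we have not addressed uniqueness.

Two further cases need other ideas. A thin $S^2\times S^{d-4}$ horizon in even $d$ cannot be balanced in this way, because an even sphere has no Killing field of constant nonzero length. For a single helical ring, the leading force does not fix all the invariant normal displacements, so the next order in (2.7) is needed.

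## A Zero modes of the black brane

We prove the Lemma. The absence of regular static scalar perturbations was shown mode by mode in [17]. We give a direct argument in the form needed here, using the cylindrical variables of [18].

### A.1 The operator and the translations

On $\tau$-independent functions,
$$\Delta=(AB^{m+1})^{-1}\partial_i(1-U^2)\partial_i .$$
Two integrations give a regular radial solution of $-\Delta\Psi=\rho^{-\sigma-2}$ which is positive and comparable to $\rho^{-\sigma}$.

Solve $\nabla^*\nabla h=J$ on large domains with zero boundary values. Kato's inequality and the maximum principle give $|h|\le C\|J\|\Psi$. Schauder estimates allow us to pass to the limit. A decaying solution of $\nabla^*\nabla h=0$ vanishes, because $|h|^2$ is subharmonic. This proves (i).

Put $x_e=P(\rho)\,e\cdot y/\rho$. It is harmonic if
$$\big(\rho^m(1-U^2)P'\big)'=m\rho^{m-2}(1-U^2)P .$$
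The solution that is regular and positive at $\rho_H$ is increasing. It is therefore not the decaying solution, and can be normalized so that $P=\rho+O(\rho^{2-m})$, with the corresponding bounds on derivatives. Hence $k_e=O(\rho^{-m})$. The $\tau\tau$ component of $k_e$ is proportional to $AA'P'\,e\cdot y$. This proves (ii).

Since $\mathcal S$ is Ricci-flat, $\Delta_Lk_e=\nabla^2\Delta x_e=0$. The curvature is $O(\rho^{-m-1})$, so $\Delta_L$ is a compact perturbation of $\nabla^*\nabla$ and has index zero. Integration by parts shows that its range is orthogonal to the $k_e$. For (iii) it remains to show that the $k_e$ span the kernel.

### A.2 The kernel

Let $h\in\mathcal X_\sigma$ satisfy $\Delta_Lh=0$. The operator is real, so we may take $h$ real. On components with an index along $\mathbb R^p$ we have $\Delta_L=\nabla^*\nabla$, so these components vanish. Thus $h$ is a tensor on $\mathcal S$.

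From $\nabla^*\nabla h=O(\rho^{-m-1})$ and (i), we get $h=O(\rho^{-\sigma'})$ with all derivatives, for every $\sigma'<m-1$. The trace and divergence of $h$ are annihilated by $\nabla^*\nabla$ and decay, so they vanish. Hence $h$ solves the linearized Einstein equations. We show that its odd and even parts under $\tau\to-\tau$ are pure gauge.

**The odd part.** It equals $2A^2d\tau\cdot a$, where the spatial 1-form $a$ is smooth up to the horizon. Its field equation is $\operatorname{div}(A^3da)=0$ on a slice of constant $\tau$.

Multiply by $a$ and integrate. There is no boundary term at the horizon. The term at infinity is $O(\rho^{m-1-2\sigma'})$, which tends to zero for $\sigma'$ near $m-1$. So $da=0$. The slice is simply connected, so $a=da_0$, and the odd part is the Lie derivative of the metric along $a_0\partial_\tau$.

**The even part.** This is a static perturbation. For a static metric $A^2d\tau^2+g_\Sigma$ define
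$$\phi=\log\frac{1+A}{1-A},\qquad q=(1-A^2)^{2/(m-1)}g_\Sigma .$$
The vacuum equations become
$$\Delta_q\phi=0,\qquad \operatorname{Ric}(q)=\coth\phi\;\nabla^2\phi+\frac{|\nabla\phi|^2q-d\phi^2}{m-1}. \tag{A.1}$$
The background is the half-cylinder $q=ds^2+d\Omega_m^2$, with $s=\log(\rho/\rho_H)$ and $\phi=(m-1)s$.

Since $1-A^2$ is comparable to $\rho^{1-m}$, the variations $\dot\phi$ and $\dot q$ are $O(\rho^{m-1-\sigma'})$. They therefore grow subexponentially in $s$, together with their derivatives. Smoothness on $\mathcal S$ makes $\dot\phi$ odd and $\dot q$ invariant under $s\to-s$.

Subtract the Lie derivative along the field $Y$ defined by
$$Y^s=\frac{\dot\phi}{m-1},\qquad \partial_sY_a=\dot q_{sa}-\nabla_aY^s,\qquad Y_a|_{s=0}=0,$$
where $a$ is now an index on $S^m$. By its parity, $Y$ is smooth on $\mathcal S$. We are left with
$$\dot\phi=0,\qquad \dot q=2u\,ds^2+w(s),$$
where $w(s)$ is a tensor on $S^m$, and $u$ and $w$ grow subexponentially.

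*The function $u$ vanishes.* Bochner's formula and (A.1) give
$$\Delta|\nabla\phi|^2-\coth\phi\,\nabla\phi\cdot\nabla|\nabla\phi|^2=2|\nabla^2\phi|^2 .$$
The background has $\nabla^2\phi=0$, so the linearization is
$$u''+\Delta_{S^m}u-(m-1)\coth\phi\;u'=0 . \tag{A.2}$$

On the horizon, $|\nabla\phi|$ is twice the surface gravity. A smooth perturbation at fixed period of $\tau$ does not change this, so $u=0$ at $s=0$. The positive function $\cosh\phi$ solves (A.2) and grows exponentially. The maximum principle gives $|u|\le c\cosh\phi$ for every $c>0$, so $u=0$.

*The tensor $w$ is pure gauge.* The first equation in (A.1) now gives $\operatorname{tr}w'=0$, and the mixed components of the second give $\operatorname{div}w'=0$. The tangential components give
$$w''+(m-1)\coth\phi\;w'=\mathcal Dw,\qquad \mathcal Dw=2\operatorname{Ric}'_{S^m}(w)-2(m-1)w, \tag{A.3}$$
where $\operatorname{Ric}'_{S^m}$ is the linearized Ricci tensor of the unit sphere.

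Use the York decomposition $w=w_{TT}+\mathcal L_Wd\Omega_m^2+\nu\,d\Omega_m^2$. Since $w'$ is transverse and traceless, only $w_{TT}$ depends on $s$. The operator $\mathcal D$ preserves the transverse traceless tensors and their orthogonal complement. On the former it equals $\nabla^*\nabla+2$.

Hence $I(s)=\|w_{TT}\|^2_{L^2(S^m)}$ satisfies
$$(\sinh\phi\;I')'\ge4\sinh\phi\;I .$$
It follows that $I'\ge0$. If $I(s_0)>0$ for some $s_0>0$, then $I''+CI'\ge4I$ for $s\ge s_0$, and $I$ grows exponentially. This is excluded, so $w_{TT}=0$.

Equation (A.3) now reads $\mathcal D(\nu\,d\Omega_m^2)=0$, and its trace is $\Delta_{S^m}\nu=-m\nu$. Thus $\nu$ is a first spherical harmonic, and $\nu\,d\Omega_m^2=-\nabla^2\nu$ is also a Lie derivative. So the even part is pure gauge.

**The gauge vector.** We have shown that $h=\mathcal L_Zg_{\mathcal S}$, with $Z$ smooth and independent of $\tau$. Since $h$ is transverse and traceless, $\nabla^*\nabla Z=0$.

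Fix $\sigma'\in(0,1)$. The second derivatives of $Z$ satisfy
$$|\nabla^2Z|\le C\big(|\mathrm{Rm}||Z|+|\nabla h|\big).$$
Since $|\mathrm{Rm}|=O(\rho^{-3})$, Gronwall's inequality along radial geodesics gives $Z=O(\rho)$ and $\nabla Z=O(1)$.

The components of $Z$ in the coordinates $(\tau,y)$ then have second derivatives $O(\rho^{-1-\sigma'})$. So $\partial Z$ tends to a constant matrix, with error $O(\rho^{-\sigma'})$. Because $h$ decays, this matrix is that of a rotation of $y$. That rotation is a Killing field, and we subtract it.

Now $Z=O(\rho^{1-\sigma'})$, and $\nabla^*\nabla Z=0$ shows that the flat Laplacian of each component is $O(\rho^{-2-\sigma'})$. Hence $Z$ tends to a constant vector. Subtracting a suitable $\nabla x_e+c\,\partial_\tau$ leaves a decaying solution of $\nabla^*\nabla Z=0$, which vanishes. Therefore $h=2k_e$. ∎

## B The force integral

We prove (2.8), in rescaled variables. Let $r_0\mathcal G_1$ be the first-order term of the Einstein tensor of $\bar g$. The zeroth-order term vanishes, so the Bianchi identity shows that $\mathcal G_1$ is divergence-free for $g_B$. It is smooth on $\mathcal S$, and $k_e=\nabla^2x_e$ is traceless. Hence
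$$\langle E_1,k_e\rangle=\langle\mathcal G_1,\nabla^2x_e\rangle=\lim_{\rho\to\infty}\oint\mathcal G_1(\nabla x_e,\mathbf n), \tag{B.1}$$
where $\mathbf n$ is the outward unit normal. Only the leading behaviour of $\mathcal G_1$ at large $\rho$ is needed.

### B.1 Tension and rotation

For $\rho\ge2$ we have $\bar g=\eta+b_0+O(\rho^{2-2m})$, where
$$b_0=\rho^{1-m}\Big(dT^2+\frac{dy^2}{m-1}\Big).$$
Expand the linearized Einstein operator of $\eta$ as $\mathcal A_0+r_0\mathcal A_1+\dots$, and the divergence of $\eta$ as $D_0+r_0D_1+\dots$. Without struts, the counting rule gives
$$\mathcal G_1=\mathcal A_1b_0+O(\rho^{1-2m}).$$
The term $\mathcal A_1b_0$ is homogeneous of degree $-m$. This proves $E_1=O(\rho^{-m})$, and the remainder does not contribute to (B.1).

Regard $b_0$ as a distribution on $\mathbb R^{m+1}$. Its trace reverse with respect to $\eta_0$ is $\rho^{1-m}S$, where
$$S^{\alpha\beta}=V^\alpha V^\beta-\frac{\eta_0^{\alpha\beta}}{m-1}$$
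has worldvolume indices only. Thus $b_0$ is in harmonic gauge, and
$$\mathcal A_0b_0=-\tfrac12\Delta(\rho^{1-m})\,S=\tfrac12(m-1)|S^m|\,S\,\delta(y).$$
The distribution $\mathcal A_1b_0$ has degree $-m>-(m+1)$, so it is a locally integrable function with no part supported at $y=0$.

Since $\eta$ is flat, the linearized Bianchi identity gives $D_0\mathcal A_1b_0=-D_1\mathcal A_0b_0$. The tensor $S$ has no normal components, so only a connection term enters the normal part of $D_1(S\delta)$. That part equals $S^{\alpha\beta}K_{\alpha\beta}\,\delta$. Gauss's theorem now yields
$$\oint(\mathcal A_1b_0)(e,\mathbf n)=-\tfrac12(m-1)|S^m|\,S^{\alpha\beta}K_{\alpha\beta}\cdot e=\tfrac12|S^m|\big(\operatorname{tr}K-(m-1)K(V,V)\big)\cdot e .$$
This is (2.8) with the force (2.1).

### B.2 The struts

Here $m=2$. At first order, the contribution of $f$ adds to the one above. Its leading part is the Einstein tensor of
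$$d\rho^2+\rho^2\big(d\theta^2+e^{2\varepsilon f(\theta)}\sin^2\theta\,d\psi^2\big)$$
times flat space, and is $O(\varepsilon\rho^{-2})$.

The angular metric has Gauss curvature $1-\varepsilon(f''+2\cot\theta\,f')+O(\varepsilon^2)$. So, to first order, the only nonzero component of the Einstein tensor along $N$ is
$$G_{\rho\rho}=\varepsilon\rho^{-2}(f''+2\cot\theta\,f').$$
Its flux is along $e_R$, and equals
$$2\pi\varepsilon\int_0^\pi(f''+2\cot\theta\,f')\cos\theta\sin\theta\,d\theta=2\pi\varepsilon\big(f(\pi)-f(0)\big)=2\pi\varepsilon\alpha_j=\tfrac12|S^2|\,r_0\,\frac{\alpha_j}{\mu_j}.$$
This is the additional term in (2.6). ∎
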